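\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}

\title[Thin limit sets and hyperconvex complements]{Thinness of limit sets and hyperconvexity of their complements for holomorphic foliations on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a holomorphic foliation of a compact K\"ahler surface whose singular points are hyperbolic and which has no foliation cycle. Deroin, Dupont and Kleptsyn showed that the complement of the limit set is a modification of a Stein space provided the limit set is thin, and asked whether a limit set other than the whole surface is always thin. We prove that it is. We also strengthen their conclusion: the complement is hyperconvex, and we find the optimal logarithmic decay rate of its bounded plurisubharmonic exhaustions in terms of the eigenvalues at the singular points. The first argument also shows that the Julia set of a rational mapping is thin unless it is the sphere.
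\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limit sets and the convexity of their complements}
Let $\FF$ be a singular holomorphic foliation of a compact connected complex surface $S$. We call \emph{minimal set} a closed saturated set which contains a leaf and in which every leaf is dense. Our main setting is the following.

\smallskip
\noindent $(*)$ \emph{$S$ is K\"ahler, the two eigenvalues of $\FF$ at each singular point are independent over $\R$, and no non-zero closed positive current is directed by $\FF$.}
\smallskip

Such singular points are called \emph{hyperbolic}, and such currents \emph{foliation cycles}. Under $(*)$, the unique ergodicity theorem of Dinh, Nguy\^en and Sibony \cite{DNS} provides a minimal set on which all leaves accumulate. This is the \emph{limit set} $\LL$.

Brunella \cite{Br} discovered that positivity of the normal bundle $N_\FF$ forces the complement of a non-singular compact saturated set to be strongly pseudoconvex. Canales \cite{Ca} derived the required positivity from the dynamics in the Levi-flat case. Deroin, Dupont and Kleptsyn then allowed singular points and fractal limit sets, at the cost of a hypothesis. Say that a closed set $\Lambda$ in the plane is \emph{thin} if Brownian motion started anywhere on $\Lambda$ almost surely visits the complement at arbitrarily small times, and that a minimal set is thin if its traces on transversals are. Their main result \cite[Theorem 1.1]{DDK} states that, under $(*)$, if $\LL$ is thin then $S\setminus\LL$ is a modification of a Stein space. They ask \cite[Question 1.3]{DDK} whether limit sets different from $S$ are thin, and whether Julia sets of rational mappings are thin.

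\subsection{Main results}
We improve both the conclusion and the hypothesis of that theorem. A manifold is \emph{hyperconvex} if it has a negative continuous plurisubharmonic (psh) function which tends to $0$ at infinity and is strictly psh off a compact set. To a hyperbolic singular point $p$ with eigenvalues $\lambda_1,\lambda_2$ we attach
\[ \kappa_p:=\frac{\pi}{\pi-|\arg(\lambda_2/\lambda_1)|}\in(1,\infty), \]
and we let $\kappa(\LL)$ be the minimum of $\kappa_p$ over the singular points lying on $\LL$, or $+\infty$ if there are none. We write $d_\LL$ for the distance to $\LL$ in $S$, and $A\asymp B$ if $A/B$ stays between two positive constants.

\begin{theorem}\label{t:main}
Assume $(*)$ and $\LL\neq S$. Then $S\setminus \LL$ is a modification of a Stein space, and it is hyperconvex. More precisely, consider the negative continuous psh functions $\rho$ on $S\setminus\LL$ which are strictly psh near $\LL$.
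\begin{enumerate}
\item Given $\varepsilon>0$, one of them satisfies $-\rho\asymp|\log d_\LL|^{-\varepsilon}$ near $\LL$ if and only if $\varepsilon<\kappa(\LL)$.
\item One of them satisfies $-\rho\asymp d_\LL^{\,\alpha}$ near $\LL$ for some $\alpha>0$ if and only if $\LL$ contains no singular point.
\end{enumerate}
\end{theorem}

Exhaustions as in (2) were known for smooth boundaries, see Ohsawa--Sibony \cite{OS} and, for Levi-flat hypersurfaces, Adachi \cite{Ad}. For the Jouanolou foliations of $\mathbb P^2$, the limit set is nowhere dense and contains the singular points \cite{AD,Ge}, so that $\kappa(\LL)$ is finite.

The second result says that the hypothesis of \cite{DDK} always holds. It needs much less than $(*)$. A singular point is of \emph{Poincar\'e type} if $0\notin[\lambda_1,\lambda_2]$; hyperbolic points are of this type. The Hausdorff content $\HH^\alpha(A)$ of $A\subset\C$ is the infimum of $\sum r_i^\alpha$ over the countable coverings of $A$ by discs of radii $r_i$. We write $D(w,r)$ for open discs, $D(r)=D(0,r)$ and $\D=D(1)$. A \emph{transversal set} of a minimal set is its image by the first integral $t$ of a foliation chart $(z,t)$ onto $\D\times\D$.

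\begin{theorem}\label{t:thin}
Let $\MM\neq S$ be a minimal set of a holomorphic foliation of a compact connected complex surface $S$. Assume that the singular points lying on $\MM$ are of Poincar\'e type. Then $\MM$ is thin. More precisely, let $\Lambda$ be a transversal set, $K\subset\Lambda$ be compact and $0<\alpha<1$. There is $c>0$ such that
\begin{equation}\label{eq:content}
\HH^\alpha\big(D(w,r)\setminus\Lambda\big)\ge c\,r^\alpha\qquad\text{for all } w\in K,\ 0<r<c .
\end{equation}
\end{theorem}

By \cite[Theorem 5.1]{DDK}, under $(*)$ the bundle $N_\FF$ has a metric of positive curvature near any thin limit set. Hence:

\begin{corollary}
Under $(*)$, either $\LL=S$, or $\LL$ is thin and $N_\FF$ has a metric whose curvature is positive in all directions on a neighborhood of $\LL$.
\end{corollary}

To prove Theorem \ref{t:thin} we show that the holonomy is equicontinuous on a disc where the complement of $\Lambda$ has small content. The model is Zalcman's rescaling lemma \cite{Za}. It does not apply directly, since holonomy maps have no common domain and may have large singular sets \cite{CDFG}. We get around this by maximizing a derivative penalized by the square of the length of the path. A nearly optimal path can be pushed to nearby leaves at a bounded cost.

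Hyperconvexity requires an estimate in the opposite direction, saying that $\Lambda$ itself is not too sparse.

\begin{theorem}\label{t:perfect}
Assume $(*)$ and $\LL\ne S$. Let $\Lambda$ be a transversal set of $\LL$ and $K\subset\Lambda$ be compact. There is $c>0$ such that $\Lambda$ meets $D(w,r)\setminus D(w,cr)$ for all $w\in K$ and $0<r<c$.
\end{theorem}

This property, uniform perfectness, is classical for finitely generated Kleinian groups and for Julia sets \cite{Po,MR}, where the maps are globally defined. Our proof is an area argument in the spirit of Denjoy, applied to the collars of short geodesics. Theorem \ref{t:main} is then obtained by gluing transverse Poincar\'e metrics with an explicit function near each singular point. The gluing scheme comes from \cite{Br} and \cite[Section 6]{DDK}.

\subsection{Kleinian groups and Julia sets}
For Riccati foliations, thinness is deduced in \cite{DDK} from the solution of the Ahlfors measure conjecture. Theorem \ref{t:thin} makes this deep input unnecessary. Polynomial Julia sets are thin by \cite[Theorem 1.4]{DDK}, whose proof uses that they bound the basin of infinity. We treat all rational mappings.

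\begin{theorem}\label{t:julia}
Let $f$ be a rational mapping of degree at least two whose Julia set $J$ is not the sphere. Then $J$ is thin, and it satisfies \eqref{eq:content} in local coordinates for every $0<\alpha<1$.
\end{theorem}

Two questions are left open. We do not treat minimal sets through singular points outside the Poincar\'e type. Nor do we prove that $\LL\neq S$ has zero Lebesgue measure. That statement would contain the Ahlfors conjecture, and its analogue for Julia sets is false \cite{BC}.

\subsection{Organization of the article}
Section \ref{s:prelim} sets up uniform charts and recalls the positivity of $N_\FF$. Theorems \ref{t:thin} and \ref{t:perfect} are proved in Sections \ref{s:thin} and \ref{s:perfect}, which are independent of each other. Section \ref{s:convex} contains the construction of the exhaustions and the proof that their rate is optimal. Julia sets are treated in Section \ref{s:julia}.

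\section{Preliminaries}\label{s:prelim}

\subsection{Uniform charts}
Let $\MM$ be as in Theorem \ref{t:thin}. Denote by $S^*$ the regular part of $\FF$ and put $\MM^*=\MM\cap S^*$. The boundary of $\MM^*$ in $S^*$ is non-empty and saturated, so $\MM$ is nowhere dense by minimality.

Near a singular point $p\in\MM$, choose a vector field defining $\FF$ whose eigenvalues have negative real parts. Its time-one map $\sigma$ is a contraction which preserves each leaf, and the quotient of a punctured neighborhood of $p$ by $\sigma$ is compact. We fix a hermitian metric on $S^*$ which is $\sigma$-invariant on such a neighborhood, for each $p$. There is a compact set $\MM_0\subset\MM^*$ such that every other point of $\MM^*$ is of the form $\sigma^k(q_0)$, with $k\geq1$ and $q_0\in\MM_0$ in one of these neighborhoods.

Take finitely many small foliation charts $(z_i,t_i)$ onto $D(3)\times D(3)$ whose unit bidiscs cover $\MM_0$, and put $\Lambda_i=t_i(\MM)$. For $q\in\MM_0$, choose $i=i(q)$ such that $q$ lies in the $i$-th unit bidisc, and set
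\[ y_q=t_i(q),\qquad (z_q,t_q)=(z_i-z_i(q),\,t_i-y_q). \]
For $q=\sigma^k(q_0)$, set $i(q)=i(q_0)$, $y_q=y_{q_0}$ and $(z_q,t_q)=(z_{q_0},t_{q_0})\circ\sigma^{-k}$. For $w\in D(2)$, let $q(w)$ be the point with coordinates $(0,w)$ in the chart at $q$, and let
\[ \Lambda_q=\{w\in D(2): q(w)\in\MM\},\qquad \Omega_q=D(2)\setminus\Lambda_q . \]
We multiply the metric by a large constant, so that paths of length one are short in these charts. The length of a leafwise path $\gamma$ is denoted $|\gamma|$.

If $w\in\Lambda_q$ and $\gamma$ is a leafwise path from $q(w)$ to $q'$, we denote by $h_\gamma$ its holonomy, read from $t_q$ to $t_{q'}$. It is a germ at $w$, and $h_\gamma(w)=0$. There are constants $C_0\ge2$ and $r_0,r_1\in(0,1)$ for which the following hold whenever $w\in\Lambda_q\cap D(r_0)$ and $|\gamma|\le1$.
\begin{itemize}
\item[(P1)] $h_\gamma$ is a univalent map $D(w,r_0)\to D(2)$ with $C_0^{-1}\le|h_\gamma'|\le C_0$. It \emph{respects} $\MM$, that is, it sends $\Lambda_q$ into $\Lambda_{q'}$ and $\Omega_q$ into $\Omega_{q'}$.
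\item[(P2)] If $w'\in\Lambda_q\cap D(w,r_0)$, then $q(w')$ is joined to $q'(h_\gamma(w'))$ by a leafwise path of length at most $|\gamma|+C_0|w'-w|$, whose holonomy from $t_q$ to $t_{q'}$ is $h_\gamma$.
\item[(P3)] There is a finite set $\GG$, independent of $q,w,\gamma$, of univalent maps $g:D(y_g,2r_1)\subset D(3)\to D(3)$, each going from a coordinate $t_i$ to a coordinate $t_j$ and respecting $\MM$, with the following property. Read from $t_{i(q)}$ to $t_{i(q')}$, the germ $h_\gamma$ is the germ of some $g\in\GG$ at a point of $D(y_g,r_1)$.
\end{itemize}
Indeed, a power of $\sigma$ brings $q$ and $\gamma$ into a fixed compact part of $S^*$, where only finitely many charts occur. There (P1) and (P3) follow from compactness. For (P2), translate $\gamma$ in the coordinate $t_q$ and join its new endpoint to $q'(h_\gamma(w'))$ inside a plaque.

Since the finitely many closed sets $\Lambda_i$ are nowhere dense, we also have:
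\begin{itemize}
\item[(P4)] For every $\eta\in(0,1)$ there is $\eta'>0$ such that $\Omega_q\cap D(\eta)$ contains a disc of radius $\eta'$ for all $q\in\MM^*$.
\end{itemize}

\subsection{Pushing paths to nearby leaves}\label{ss:push}
Let $w\in\Lambda_q\cap D(r_0)$ and let $\gamma$ be a leafwise path from $q(w)$, cut into pieces $\gamma_1,\dots,\gamma_n$ of length at most one. Let $q_k$ be the endpoint of $\gamma_k$, and put
\[ \ell_k=|\gamma_1|+\dots+|\gamma_k|,\qquad h_0(w')=w'-w,\qquad h_k=h_{\gamma_k}\circ\dots\circ h_{\gamma_1}. \]

\begin{lemma}\label{l:push}
Let $\Delta\subset D(r_0)$ be a closed disc containing $w$, and $1\le k\le n$. Assume that $h_j$ is defined and satisfies $|h_j|<r_0/C_0$ on $\Delta$ for all $j<k$. Then $h_k$ is defined and univalent on $\Delta$, and respects $\MM$. For every $w'\in\Lambda_q\cap\Delta$ there is a leafwise path $\gamma'$ from $q(w')$ with
\[ |\gamma'|\le\ell_k+C_0\sum_{j<k}|h_j(w')|,\qquad |h_k'(w')|\le C_0|h_{\gamma'}'(w')| . \]
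\end{lemma}

\begin{proof}
The first assertion follows from (P1), which also gives $|h_k|<r_0$. Let $\gamma'$ be the concatenation of the $k$ paths given by (P2). It ends at $q''=q_k(h_k(w'))$, and $h_{\gamma'}$ is $h_k$ followed by the change of coordinate from $t_{q_k}$ to $t_{q''}$. The latter is controlled by (P1) for a constant path.
\end{proof}

\subsection{Normal bundle and hyperbolic holonomy}
A hermitian metric on $N_\FF$ reads locally $m=e^{-\psi}|\omega|$, where $\omega$ is a holomorphic $1$-form with isolated zeros defining $\FF$. We call $\psi$ a \emph{weight} of $m$. The following is \cite[Theorem 3.3]{DDK}; the balls produced there are arbitrarily small, hence may be taken disjoint.

\begin{theorem}[Deroin--Dupont--Kleptsyn]\label{t:DDK}
Assume $(*)$ and let $M>0$. There is a smooth metric $m$ on $N_\FF$ whose weights are strictly subharmonic along the leaves, with the following property. Each singular point has coordinates $(x,y)$ onto the unit ball in which $\FF$ is defined by $\lambda_1x\partial_x+\lambda_2y\partial_y$ and $\psi-M(|x|^2+|y|^2)$ is strictly psh.
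\end{theorem}

The next lemma is of a well-known kind, compare \cite{BLM,DK}.

\begin{lemma}\label{l:hyp}
Assume $(*)$ and take $\MM=\LL\ne S$. The sets $\Lambda_i$ have no isolated point, and some leafwise loop $\gamma_*$ in $\LL$ satisfies $|h_{\gamma_*}'(0)|>1$.
\end{lemma}

\begin{proof}
If $\LL$ had an isolated plaque, then by minimality $\LL\cap S^*$ would be a single properly embedded leaf. By the Remmert--Stein theorem $\LL$ would be a compact curve, and would define a foliation cycle.

In linearizing coordinates at a hyperbolic singular point, each leaf is a punctured axis or accumulates on both axes. So if $\LL$ contains a singular point, it contains an axis, whose holonomy has a multiplier of modulus different from $1$.

Assume that $\LL$ has no singular point. By Theorem \ref{t:DDK} and compactness, there is $c>0$ such that each $q\in\LL$ is the origin of a leafwise path of length at most one along which $\psi$ increases by at least $c$. Rescale the $t_q$ by bounded factors so that $|dt_q|=m$ at $q$. The holonomies of these paths then satisfy $|h(w)|\le e^{-c/2}|w|$ on a fixed disc $D(r)$. Follow such paths one after the other, through points $q_0,q_1,\dots$, and choose $n<n'$ with $n'-n$ large and $q_{n'}$ very close to $q_n$. Projecting along plaques onto the transversal at $q_n$, we get a holonomy map from $D(r)$ into $D(r/2)$. Its attracting fixed point is the limit of the orbit of $0$, so it lies in $\LL$. Reverse the corresponding loop.
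\end{proof}

\section{Minimal sets are thin: proof of Theorem \ref{t:thin}}\label{s:thin}

Fix $0<\alpha<\beta<1$ and put $\nu=\beta-\alpha$. Constants in this section depend only on $\alpha$, $\beta$ and the data of Section \ref{s:prelim}. Note that a disc of radius $r$ has content $r^\alpha$.

\subsection{A weight adapted to a covering}

\begin{lemma}\label{l:circle}
Let $D_i$ be discs of radii $r_i$, and let $s>0$ satisfy $A:=\sum r_i^\alpha\le(s/4)^\alpha$. Every $w\in\C$ is the center of a circle of radius in $[s,2s]$ on which
\[ \sum_i \frac{r_i^\alpha}{d(\cdot,D_i)^\beta}\le\frac{4A}{(1-\beta)s^{\beta}} . \]
\end{lemma}

\begin{proof}
The distances from $w$ to the points of $\overline{D_i}$ form an interval $I_i$ of length at most $2r_i$. As $\sum r_i\le A^{1/\alpha}\le s/4$, the set $I=[s,2s]\setminus\bigcup I_i$ has measure at least $s/2$. Moreover $\int_I d(t,I_i)^{-\beta}dt\le 2s^{1-\beta}/(1-\beta)$. Choose a radius $t\in I$ at which $\sum r_i^\alpha d(t,I_i)^{-\beta}$ is at most its mean over $I$.
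\end{proof}

Fix $q\in\MM^*$, $r\le r_0$, and a covering of $\Omega_q\cap D(r)$ by discs $D_i$ of radii $r_i$. For $w\in D(r)$, define
\[ U(w)=\frac1{(r-|w|)^{\nu}}+\sum_i\frac{r_i^\alpha}{d(w,D_i)^\beta}\in(0,\infty],\qquad R(w)=U(w)^{-1/\nu}. \]
Thus $0\le R(w)\le r-|w|\le 1$, and $R(w)>0$ implies $w\in\Lambda_q$.

\begin{lemma}\label{l:weight}
There is $C_1\ge4$ such that, if $0<s\le R(w)/C_1$, then
\begin{enumerate}
\item $\HH^\alpha(\Omega_q\cap D(w,s))\le s^\alpha\,(s/R(w))^\nu$;
\item $R\ge R(w)/C_1$ on some circle of center $w$ and radius in $[s,2s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $s'>0$, the discs with $d(w,D_i)<s'$ satisfy
\[ \sum r_i^\alpha\le s'^{\beta}U(w)=s'^\alpha(s'/R(w))^\nu . \]
Taking $s'=s$ gives (1). Take now $s'=4s$. If $C_1$ is large, Lemma \ref{l:circle} applies to these discs, and gives a circle on which they contribute at most $16U(w)/(1-\beta)$ to $U$. On this circle, every other term of $U$ is at most twice its value at $w$. Enlarging $C_1$, we get (2).
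\end{proof}

\subsection{A bound for the derivative of the holonomy}
This is the heart of the proof.

\begin{proposition}\label{p:zalcman}
There is a constant $Q_0$, independent of $q$, $r$ and the covering, such that $|h_\gamma'(w)|\,R(w)\le Q_0$ for all $w\in\Lambda_q\cap D(r)$ and all leafwise paths $\gamma$ from $q(w)$.
\end{proposition}

\begin{proof}
For $\mu>0$, put
\[ Q=\sup_{w,\gamma}\ |h_\gamma'(w)|\,R(w)\,e^{-\mu|\gamma|^2}. \]
This is finite, because $|h_\gamma'(w)|\le C_0^{|\gamma|+1}$. It is enough to bound $Q$ independently of $\mu$, and we may assume $Q>2\max(C_0,C_1)$. Put $C_2=12C_0C_1$ and fix $\eta\in(0,1)$ with
\[ C_2\eta<r_0/C_0,\qquad C_0C_2\eta\le1/5 . \]
Choose $w$ and $\gamma$ such that $M=|h_\gamma'(w)|$ and $\ell=|\gamma|$ satisfy
\begin{equation}\label{eq:nearmax}
MR(w)e^{-\mu\ell^2}>Q/2 .
\end{equation}
Then $M>C_0$, so $\ell>1$ by (P1). Cut $\gamma$ into $n=\lceil\ell\rceil$ pieces of equal length, which lies in $(1/2,1]$, and use the notation of Section \ref{ss:push}. Put
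\[ a_k=e^{-\mu(\ell^2-\ell_k^2)}\le e^{-\mu\ell(n-k)/2},\qquad \Sigma=\sum_{k<n}a_k . \]
We have $\Sigma\le n\le2\ell$ and $\Sigma\le 2/(\mu\ell)$. Consequently, for all $k\leq n$,
\begin{equation}\label{eq:cost}
\mu(\ell_k+\Sigma/5)^2-\mu\ell_k^2\le\frac{2\mu\ell\Sigma}5+\frac{\mu\Sigma^2}{25}\le\frac45+\frac4{25}<1 .
\end{equation}

Let $s=\eta/M$. By \eqref{eq:nearmax}, $s/R(w)\le2/Q\le1/C_1$. Let $\Delta$ be the closed disc bounded by the circle of Lemma \ref{l:weight}(2). We claim that, for $0\le k\le n$,
\begin{equation}\label{eq:ind}
h_k\text{ is defined on }\Delta\quad\text{and}\quad |h_k|\le C_2\eta\,a_k\ \text{ on }\Delta .
\end{equation}
For $k=0$ we have $|h_0|\le2\eta/M\le2\eta a_0$ by \eqref{eq:nearmax}. Assume \eqref{eq:ind} for the indices less than $k$. Then Lemma \ref{l:push} applies, and $h_k$ is defined on $\Delta$. A point $w'\in\partial\Delta$ has $R(w')\ge R(w)/C_1>0$, so it lies in $\Lambda_q$. The path $\gamma'$ attached to it by Lemma \ref{l:push} has length at most $\ell_k+\Sigma/5$. The definition of $Q$, then \eqref{eq:cost}, then \eqref{eq:nearmax} give
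\[ |h_k'(w')|\le\frac{C_0\,Q\,e^{\mu|\gamma'|^2}}{R(w')}\le\frac{3C_0C_1\,Q\,e^{\mu\ell_k^2}}{R(w)}\le6C_0C_1Ma_k . \]
By the maximum principle this bound holds on all of $\Delta$. Since $h_k(w)=0$ and $\Delta$ has radius at most $2\eta/M$, we obtain \eqref{eq:ind}.

Hence $H(\zeta)=h_n(w+s\zeta)$ is univalent on $\D$, with $H(0)=0$ and $|H'(0)|=\eta$. By Koebe's theorems, $H^{-1}$ is defined on $D(\eta/4)$ and has bounded distortion on $D(\eta/8)$. By (P4), $\Omega_{q_n}\cap D(\eta/8)$ contains a disc of definite radius. Pulling it back, we find in $\Omega_q\cap D(w,s)$ a disc of radius $cs$, where $c>0$ is a constant. Lemma \ref{l:weight}(1) now gives $c^\alpha\le(2/Q)^\nu$, which bounds $Q$.
\end{proof}

\begin{proposition}\label{p:montel}
There are $\delta,\delta'>0$ with the following property. Let $q\in\MM^*$ and $r\le r_0$ satisfy
\begin{equation}\label{eq:small}
\HH^\alpha(\Omega_q\cap D(r))<\delta r^\alpha .
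\end{equation}
Then, for every $w\in\Lambda_q\cap D(\delta'r)$ and every leafwise path $\gamma$ from $q(w)$, the germ $h_\gamma$ extends to a univalent map $D(\delta'r)\to D(r_0)$ which respects $\MM$.
\end{proposition}

\begin{proof}
Let $c_0=2^{-1-1/\nu}$. Assuming $Q_0\geq 1$, choose $\delta'\le1/4$ with $4\delta'C_0Q_0/c_0<r_0/C_0$, and put $s=\delta'r$. Define $R$ using a covering with $\sum r_i^\alpha<\delta r^\alpha$. If $\delta$ is small in terms of $\delta'$, Lemma \ref{l:circle} gives a closed disc $\Delta$ of center $0$ and radius in $[s,2s]$ such that $U\le2(r/2)^{-\nu}$ on $\partial\Delta$. This means $R\ge c_0r$ on $\partial\Delta$.

Cut $\gamma$ into pieces of length at most one. We have $|h_0|\le4s<r_0/C_0$ on $\Delta$. If $|h_j|<r_0/C_0$ on $\Delta$ for all $j<k$, then Lemma \ref{l:push} and Proposition \ref{p:zalcman} give $|h_k'|\le C_0Q_0/(c_0r)$ on $\partial\Delta$, hence on $\Delta$. Therefore $|h_k|\le4sC_0Q_0/(c_0r)<r_0/C_0$, and we conclude by induction.
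\end{proof}

\subsection{End of the proof}
We first bound $r^{-\alpha}\HH^\alpha(\Omega_q\cap D(r))$ from below, uniformly in $q\in\MM^*$ and $r\le r_0$. This implies \eqref{eq:content}, since changes of transverse coordinate have bounded distortion on compact sets. Let $B$ be the supremum of $|h_\gamma'(0)|$ over all $q\in\MM^*$ and all leafwise paths $\gamma$ from $q$.

\emph{If \eqref{eq:small} holds for some $(q,r)$, then $B$ is finite.} Indeed, Proposition \ref{p:montel} and Cauchy's inequality bound the derivative of the holonomy along all paths starting on $T=\{q(w):w\in\Lambda_q\cap D(\delta'r/2)\}$. By minimality and compactness, each point of $\MM_0$ is joined to $T$ by a leafwise path of bounded length. A point $\sigma^k(q_0)$ is joined to $q_0$ by a flow line, whose holonomy is the identity in our charts. The chain rule gives $B<\infty$.

If \eqref{eq:small} never holds we are done, so assume $B<\infty$. Reversing paths, we have $B^{-1}\le|h_\gamma'(0)|\le B$. Fix $q_*\in\MM^*$ and an open disc $\Delta_*\subset\Omega_{q_*}$ whose boundary contains a point $w_*\in\Lambda_{q_*}\cap D(r_0)$. Let $(q,r)$ satisfy \eqref{eq:small}. The positive constants $c_1,\dots,c_4$ below do not depend on $(q,r)$.

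By minimality, there are leafwise paths from $q$ to points $q_*(w)$ with $w$ arbitrarily close to $w_*$. Read the holonomy of such a path from $t_q$ to $t_{q_*}$. By Proposition \ref{p:montel}, (P1) and Koebe's theorems, it is univalent on $D(c_1r)$, respects $\MM$, and has derivative between $c_1$ and $1/c_1$ in modulus there. Its image contains $D(w,c_2r)$. When $w$ is close enough to $w_*$, this disc contains a subdisc of $\Delta_*$ of radius $c_3r$. Hence $\Omega_q\cap D(r)$ contains a disc of radius $c_4r$. In all cases the content is at least $\min(\delta,c_4^\alpha)r^\alpha$, and \eqref{eq:content} is proved.

Thinness now follows by a standard argument.

\begin{lemma}\label{l:brownian}
If \eqref{eq:content} holds at $w\in\Lambda$ for all small $r$, then Brownian motion from $w$ almost surely leaves $\Lambda$ at arbitrarily small times.
\end{lemma}

\begin{proof}
Frostman's lemma gives a probability measure, compactly supported in $D(w,r)\setminus\Lambda$, which gives mass at most $C(s/r)^\alpha$ to every disc of radius $s$. Its Green potential in $D(w,2r)$ is at least $\log2$ at $w$, and is bounded everywhere by a constant $C'$ independent of $r$. So the motion hits the support before leaving $D(w,2r)$ with probability at least $(\log2)/C'$. Let $r\to0$ and apply Blumenthal's zero-one law.
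\end{proof}

\section{The limit set is uniformly perfect: proof of Theorem \ref{t:perfect}}\label{s:perfect}

In this section and the next, we assume $(*)$ and take $\MM=\LL\neq S$. Poincar\'e metrics have curvature $-1$, and are defined component by component.

\begin{lemma}\label{l:local}
Let $Y$ be a disc, the plane or an elliptic curve. Let $\Lambda\subset Y$ be closed, non-empty and without isolated point, and let $V\subset Y$ be open. Let $e^u\geq 1$ be the ratio of the Poincar\'e metric of $V\setminus\Lambda$ to that of $Y\setminus\Lambda$. Then $u$ tends to $0$ at every point of $\Lambda\cap V$.
\end{lemma}

\begin{proof}
If the Poincar\'e ball of $Y\setminus\Lambda$ with center $w$ and radius $d$ lies in $V$, Schwarz's lemma gives $e^{u(w)}\le\coth(d/2)$. Let $y\in\Lambda\cap V$ and let $y'$ be another point of $\Lambda$. The Poincar\'e metric of $Y\setminus\Lambda$ dominates that of $Y\setminus\{y,y'\}$, which is complete at $y$. So we can take $d\to\infty$ as $w\to y$.
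\end{proof}

Let $X_i=D(3)\setminus\Lambda_i$. By a \emph{geodesic} we mean a simple closed geodesic $c$ of one of the $X_i$. We denote by $\ell(c)$ its length and by $E(c)$ the part of $\Lambda_i$ that it surrounds. By Lemma \ref{l:hyp}, a Jordan curve in $X_i$ surrounding a non-empty part of $\Lambda_i$ is not homotopic to a puncture. It is therefore homotopic to a geodesic, which surrounds the same part. The Poincar\'e density of $X_i$ is at least $2/3$, so the Euclidean diameter of a closed curve is at most its Poincar\'e length.

Fix $\theta=r_1/2$. Call a pair $(c,g)$ \emph{admissible} if $g\in\GG$ goes from $t_i$ to some $t_j$, and $c$ is a geodesic of $X_i$ with $\ell(c)\le\theta/2$ and $E(c)\cap D(y_g,r_1)\neq\emptyset$. Then $c$ lies in the domain of $g$. We denote by $g_*c$ the geodesic of $X_j$ homotopic to $g(c)$, so that $E(g_*c)=g(E(c))$.

\begin{lemma}\label{l:sum}
The sum $\displaystyle C_*=\sum_{(c,g)\ \mathrm{admissible}}\Big(\frac1{\ell(c)}-\frac1{\ell(g_*c)}\Big)^+$ is finite.
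\end{lemma}

\begin{proof}
As $\GG$ is finite, we may fix $g$. Let $u$ be the function of Lemma \ref{l:local} for $Y=D(3)$, $\Lambda=\Lambda_i$ and $V=D(y_g,2r_1)$. For the Poincar\'e Laplacian of $X_i$, the curvature equation reads $\Delta u=e^{2u}-1\ge2u$. Extended by $0$ on $\Lambda_i$, the function $u$ is thus continuous and subharmonic on $V$. In particular, on $V'=D(y_g,3r_1/2)$ it is bounded and has finite Riesz mass. Hence, for the Poincar\'e area $dA$ of $X_i$,
\begin{equation}\label{eq:mass}
\int_{V'\setminus\Lambda_i}u\,dA<\infty .
\end{equation}

Let $(c,g)$ be admissible and $\ell=\ell(c)$. Define $d_c$ by $\ell\cosh d_c=\theta$, and let $N_c$ be the $d_c$-neighborhood of $c$ in $X_i$. By the collar lemma \cite[Section 3.8]{Hu}, the $N_c$ are pairwise disjoint annuli, with metric $dx^2+\ell^2\cosh^2x\,ds^2$, where $|x|<d_c$ and $s\in\R/\Z$. The curves $\{x=\mathrm{const}\}$ have length at most $\theta$ and surround $E(c)$, so $N_c\subset V'$.

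Let $\bar u(x)$ be the mean of $u$ over the two curves $\{\pm x\}\times\R/\Z$. This function is even and satisfies $(\cosh x\cdot\bar u')'\ge2\cosh x\cdot\bar u$, whereas $\cosh x$ satisfies the opposite inequality. So $\cosh x\,(\bar u'\cosh x-\bar u\sinh x)$ is non-decreasing. It vanishes at $0$, whence $\bar u(x)\ge\bar u(0)\cosh x$. Since $\cosh d_c\ge2$, we get
\[ \int_{N_c}u\,dA\ge2\ell\,\bar u(0)\int_0^{d_c}\cosh^2x\,dx\ge\frac{\theta^2}{2}\cdot\frac{\bar u(0)}{\ell}. \]
On the other hand, Schwarz's lemma for $g:V\setminus\Lambda_i\to X_j$ gives $\ell(g_*c)\le\int_ce^u\le\ell\,(1+C\bar u(0))$, because $u$ is bounded on $V'$. Thus
\[ \frac1{\ell(c)}-\frac1{\ell(g_*c)}\le\frac{C\bar u(0)}\ell\le\frac{2C}{\theta^2}\int_{N_c}u\,dA . \]
Sum over $c$ and use \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perfect}]
Let $\gamma_*$ be the loop of Lemma \ref{l:hyp}, $q_*$ its base point and $y_*=y_{q_*}$. By (P3), its holonomy is a composition $f$ of elements of $\GG$, with $f(y_*)=y_*$. Choose $\theta_1>0$ and $k_1>1$ such that this composition is defined on $D(y_*,\theta_1)$ and $|f(y)-y_*|\ge k_1|y-y_*|$ there. Define $\ell_*$ by $1/\ell_*=C_*+2/\theta+1/\theta_1$.

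We claim that, for $q\in\LL\cap S^*$, no geodesic $c_0$ of $X_{i(q)}$ with $\ell(c_0)<\ell_*$ surrounds $y_q$. Suppose that one does. By minimality there is a small $w$, with $y_q+w\in E(c_0)$, such that $q(w)$ is joined to $q_*$ by a leafwise path. Follow this path, and then $\gamma_*$ infinitely many times. By (P3) this yields a sequence $g_1,g_2,\dots$ in $\GG$, ending with the word $f$ repeated indefinitely. Put $c_k=(g_k)_*c_{k-1}$, which makes sense as long as $\ell(c_{k-1})\le\theta/2$.

Erase the loops from the finite sequence $c_0,\dots,c_k$. The resulting sequence goes from $c_0$ to $c_k$ and uses each admissible pair at most once. By Lemma \ref{l:sum},
\[ 1/\ell(c_k)\ge1/\ell(c_0)-C_*>2/\theta+1/\theta_1 . \]
So all the $c_k$ are defined, and all the $E(c_k)$ have diameter less than $\theta_1$. When the path reaches $q_*$, the set $E(c_k)$ is a neighborhood of $y_*$ in $\Lambda_{i(q_*)}$, so it contains a point $y\ne y_*$. Then $f^n(y)\in D(y_*,\theta_1)$ for all $n$, which is absurd. This proves the claim.

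If an annulus $\{r<|w|<r'\}$ lies in $\Omega_q$, its core curve has Poincar\'e length at most $2\pi^2/\log(r'/r)$. The claim gives $\log(r'/r)\le2\pi^2/\ell_*$, and the theorem follows.
\end{proof}

\section{Hyperconvexity of the complement of the limit set: proof of Theorem \ref{t:main}}\label{s:convex}

The fact that $S\setminus\LL$ is a modification of a Stein space follows from Theorem \ref{t:thin} and \cite[Theorem 1.1]{DDK}. We have to prove (1) and (2). Let $m$ be a metric given by Theorem \ref{t:DDK}, for a constant $M$ chosen in Section \ref{ss:glue}.

\subsection{Transverse Poincar\'e metrics}\label{ss:poincare}
Let $(z,t)$ be a foliation chart meeting $\LL$, with transversal set $\Lambda$. Write $m=e^{-\psi}|dt|$, let $e^\varphi|dt|$ be the Poincar\'e metric of $\D\setminus\Lambda$, and put
\[ u=\varphi(t)+\psi . \]
Off $\Lambda$, uniformly on compact subsets of $\D$, we have
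\begin{equation}\label{eq:phi}
\Delta\varphi=e^{2\varphi},\qquad \varphi=-\log d(\cdot,\Lambda)+O(1),\qquad|\nabla\varphi|\le Ce^\varphi .
\end{equation}
The second estimate is the usual consequence of uniform perfectness \cite{BP}. If $y\in\Lambda$ is nearest to $t$, Theorem \ref{t:perfect} gives $y'\in\Lambda$ with $|y'-y|\asymp|t-y|$, and one compares $\D\setminus\Lambda$ with $D(t,|t-y|)$ and with $\C\setminus\{y,y'\}$. The third follows from the first two and the interior gradient estimate for Poisson's equation.

Let now $p\in\LL$ be a singular point, with the coordinates of Theorem \ref{t:DDK}, and let $B_p(r)$ denote the ball of radius $r$ in these coordinates. Off the axes, put
\[ a=-\log|x|,\qquad b=-\log|y|,\qquad \zeta=\lambda_1\log y-\lambda_2\log x . \]
The map $\zeta$ takes values in the elliptic curve $E=\C/2\pi i(\lambda_1\Z+\lambda_2\Z)$, and its fibers in the ball are the local leaves other than the axes. Since $\LL$ has no isolated plaque, $\LL\cap B_p(1)$ is the union of the two axes and of $\zeta^{-1}(\Lambda_E)$, for a non-empty, closed, nowhere dense set $\Lambda_E\subset E$. The Poincar\'e metric $e^{\varphi_E}|d\zeta|$ of $E\setminus\Lambda_E$ satisfies \eqref{eq:phi} uniformly, by Lemma \ref{l:local} and the compactness of $E$.

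On $B_p(1/2)\setminus\LL$ we have $d_\LL\asymp\min(|x|,|y|)\,d(\zeta,\Lambda_E)$, since a small relative change of one coordinate changes $\zeta$ by a comparable amount. Hence
\begin{equation}\label{eq:dist}
-\log d_\LL=\varphi_E(\zeta)+\max(a,b)+O(1).
\end{equation}
The form $\omega=xy\,d\zeta=\lambda_1x\,dy-\lambda_2y\,dx$ defines $\FF$. Write $m=e^{-\psi_p}|\omega|$ and put
\[ u_p=\varphi_E(\zeta)+a+b+\psi_p . \]

\begin{lemma}\label{l:compare}
The difference of any two of the functions $u$, $u_p$ tends to $0$ at every regular point of $\LL$ lying in both of their charts.
\end{lemma}

\begin{proof}
Each of these functions is the logarithm of the ratio of a transverse Poincar\'e metric to $m$. Off the axes, the statement is thus Lemma \ref{l:local}. Near a point $(x_0,0)\neq p$, a branch of $t=yx^{-\lambda_2/\lambda_1}$ is a transverse coordinate, and $t\mapsto\zeta=\lambda_1\log t$ is a covering $\C^*\to E$. The pull-back of $e^{\varphi_E}|d\zeta|$ is therefore the Poincar\'e metric of $\C\setminus\widetilde\Lambda$, where $\widetilde\Lambda$ consists of $0$ and the preimage of $\Lambda_E$. So Lemma \ref{l:local} applies again. The other axis is symmetric.
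\end{proof}

\subsection{A barrier at the singular points}
The leafwise gradient of $a+b$ is unbounded near $p$, so $-u_p^{-\varepsilon}$ need not be psh there. We correct $u_p$ by a term which stays bounded away from $p$.

\begin{lemma}\label{l:barrier}
Let $0<\varepsilon<\kappa_p$. There is a constant $C_p$, depending only on $\varepsilon$ and $\lambda_2/\lambda_1$, with the following property. For every large $s_0$, there is a continuous function $F$ on $B_p(1/2)\setminus\LL$ such that $-F^{-\varepsilon}$ is psh and, with $N=\varphi_E(\zeta)+s_0+a+b$,
\[ N/C_p\le F\le N,\qquad N-F\le C_p\min(a,b). \]
\end{lemma}

\begin{proof}
Define $\xi\in\C$ by $\Re(\lambda_1\xi)=-a$ and $\Re(\lambda_2\xi)=-b$. The flow of $\lambda_1x\partial_x+\lambda_2y\partial_y$ at complex time $\tau$ adds $\tau$ to $\xi$. The quadrant $\{a,b>0\}$ corresponds to a sector of opening $\pi/\kappa_p$. We normalize the vector field so that $|\lambda_1|=1$ and this sector is
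\[ \Sigma_p=\{\xi=re^{i\vartheta}:\ |\vartheta|<\vartheta_0\},\qquad\vartheta_0=\pi/(2\kappa_p). \]
Unless otherwise stated, constants depend only on $\varepsilon$ and $\lambda_2/\lambda_1$. We have $r\asymp a+b\ge\log 4$ and $r(\vartheta_0-|\vartheta|)\asymp\min(a,b)$. Put $s=\varphi_E(\zeta)+s_0$, and take $s_0$ so large that $s\ge1$.

For $0<\mu<\kappa_p$, the function
\[ g_\mu(\vartheta)=\frac1{\mu^2}\Big(\frac{\cos\mu\vartheta}{\cos\mu\vartheta_0}-1\Big) \]
satisfies $g_\mu\asymp\vartheta_0-|\vartheta|$ and $\Delta_\xi(r^{\pm\mu}g_\mu)=-r^{\pm\mu-2}$. Fix $\mu$ with $1<\mu<\min(2,\kappa_p)$, and set
\[ \chi_1=s^{-\varepsilon-\mu}r^\mu g_\mu,\qquad\chi_2=r^{-\varepsilon}g_\varepsilon,\qquad F=\big(N^{-\varepsilon}+A\min(\chi_1,\chi_2)\big)^{-1/\varepsilon}, \]
for a constant $A$ to be chosen. Using $\chi_1$ when $r\le s$ and $\chi_2$ when $r\ge s$, we see that $\min(\chi_1,\chi_2)\le CN^{-\varepsilon-1}\min(a,b)$. This gives the stated bounds on $F$.

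We have $-F^{-\varepsilon}=\max(G_1,G_2)$, where $G_i=-N^{-\varepsilon}-A\chi_i$. Since $g_\mu\asymp g_\varepsilon$, there is $K$ such that $\chi_1<\chi_2$ for $r\le s/K$ and $\chi_2<\chi_1$ for $r\ge Ks$. So it suffices to prove that $G_1$ is psh on $\{r<2Ks\}$ and that $G_2$ is psh on $\{r>s/(2K)\}$.

Regard $G_i$ as a function of $(s,\xi)$ on its region, and put $B_1=s^{-\varepsilon-\mu}r^{\mu-2}$ and $B_2=r^{-\varepsilon-2}$. All second derivatives of $N^{-\varepsilon}$ and of $\chi_i$ are $O(B_i)$ there, and $\Delta_\xi\chi_i=-B_i$. We can therefore fix $A$ such that
\[ \Delta_\xi G_i\ge B_i,\qquad|D^2G_i|\le CB_i,\qquad\partial_sG_i\ge\varepsilon N^{-\varepsilon-1}\ge c\,s^{\mu-1}B_i . \]
For $i=1$ the last inequality uses $N\asymp s$ and $r^{2-\mu}\ge c$. For $i=2$ it uses $N\asymp r$ and $r\geq cs$.

We compute the Levi form in the local holomorphic coordinates $\tau=\lambda_1^{-1}\log x$ and $\zeta$. In them, $\xi-\tau$ is a real-affine function of $\zeta$, and $s$ depends only on $\zeta$. As $\varphi_E$ is bounded from below and satisfies \eqref{eq:phi}, the chain rule gives
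\begin{gather*}
(G_i)_{\tau\bar\tau}\ge B_i/4,\qquad|(G_i)_{\tau\bar\zeta}|\le C'B_ie^{\varphi_E},\\
(G_i)_{\zeta\bar\zeta}\ge\big(c\,s^{\mu-1}/4-C'\big)B_ie^{2\varphi_E}.
\end{gather*}
Here $C'$ may depend on $\Lambda_E$, but not on $s_0$. Since $\mu>1$, this form is positive definite when $s_0$ is large.
\end{proof}

\subsection{Construction of the exhaustions}\label{ss:glue}
Fix $0<\varepsilon<\kappa(\LL)$. Call a positive continuous function $v$ \emph{good} if $-v^{-\varepsilon}$ is strictly psh. For smooth $v$ this means
\begin{equation}\label{eq:good}
v\,i\partial\bar\partial v>(1+\varepsilon)\,i\partial v\wedge\bar\partial v .
\end{equation}
The maximum of two good functions is good. Moreover, if $-F^{-\varepsilon}$ is psh and $v$ is good, then $F+v$ is good. Indeed, the function
\[ (X,Y)\mapsto-\big((-X)^{-1/\varepsilon}+(-Y)^{-1/\varepsilon}\big)^{-\varepsilon} \]
is convex and has positive partial derivatives on $\{X,Y<0\}$.

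\emph{Singular pieces.} For each singular point $p\in\LL$, put $A_p=4C_p+4$. These numbers do not depend on the metric or on the coordinates, so we may choose $m$ by applying Theorem \ref{t:DDK} with $M\geq 8A_p$ for all $p$. Let $f_p=A_p(1-8|x|^2-8|y|^2)$. Then $\psi_p+f_p$ is strictly psh, so $\psi_p+f_p+s_0$ satisfies \eqref{eq:good} on $B_p(1/2)$ when $s_0$ is large. With $F$ given by Lemma \ref{l:barrier}, and the same large $s_0$ for all $p$, the function
\[ v_p=F+\psi_p+f_p+s_0 \]
is good on $B_p(1/2)\setminus\LL$. Outside $B_p(1/5)$ we have $\min(a,b)<2$. Hence
\begin{equation}\label{eq:shell}
\begin{aligned}
v_p&\ge u_p+2s_0+1&&\text{near }\overline{B_p(1/4)}\setminus B_p(1/5),\\
v_p&\le u_p+2s_0&&\text{near }\partial B_p(1/2).
\end{aligned}
\end{equation}

\emph{Regular pieces.} Cover $\LL_0=\LL\setminus\bigcup_pB_p(1/4)$ by finitely many open sets $V_j$, relatively compact in foliation charts, whose closures avoid the closed balls $\overline{B_p(1/5)}$. Let $u_j=\varphi_j(t_j)+\psi_j$ be the corresponding functions of Section \ref{ss:poincare}. Choose smooth functions $0\le\chi_j\le1$, compactly supported in $V_j$, such that each point of $\LL_0$ has a neighborhood on which some $\chi_j$ equals $1$. Fix $\delta>0$ so small that each $\psi_j+\delta\chi_j$ is strictly subharmonic along the leaves, and put
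\[ v_j=u_j+\delta\chi_j+2s_0\quad\text{on }V_j\setminus\LL . \]
Let $\varpi_j=i\,dz_j\wedge d\bar z_j+e^{2\varphi_j}i\,dt_j\wedge d\bar t_j$. Since $\varphi_j\to+\infty$ at $\LL$, the estimates \eqref{eq:phi} give, near $\LL$,
\begin{equation}\label{eq:levi}
i\partial\bar\partial v_j\ge c\,\varpi_j,\qquad i\partial v_j\wedge\bar\partial v_j\le C\varpi_j .
\end{equation}
As $v_j\to+\infty$ at $\LL$, the function $v_j$ is good near $\LL$.

\emph{Gluing.} At each point of $S\setminus\LL$ close to $\LL$, let $v$ be the maximum of those $v_j$ and $v_p$ which are defined there. Let $q\in\LL$ lie on the boundary of one of the sets $V_j$, $B_p(1/2)$. We check that, near $q$, the corresponding function is smaller than another one whose set contains $q$. By Lemma \ref{l:compare} and \eqref{eq:shell}:
\begin{itemize}
\item if $q\in\partial V_j\cap\LL_0$, then $v_j<v_k$ near $q$, where $k$ is such that $\chi_k=1$ near $q$;
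\item if $q\in\partial V_j\cap B_p(1/4)$, then $v_j<v_p$ near $q$;
\item if $q\in\partial B_p(1/2)$, then $q\in\LL_0$ and $v_p<v_k$ near $q$, with $k$ as above.
\end{itemize}
So every point of $\LL$ has a neighborhood $O$ such that $v$ is the maximum of finitely many good functions defined on all of $O\setminus\LL$. Hence $v$ is good on $\mathcal V\setminus\LL$ for some neighborhood $\mathcal V$ of $\LL$. By \eqref{eq:phi}, \eqref{eq:dist} and Lemma \ref{l:barrier}, we have $v\asymp|\log d_\LL|$ near $\LL$. For small $c>0$, the function $\rho=\max(-v^{-\varepsilon},-c)$, extended by $-c$ away from $\LL$, has the properties required in (1).

If $\LL$ has no singular point, only the $v_j$ occur, and $v=-\log d_\LL+O(1)$. By \eqref{eq:levi}, $-e^{-\alpha v}$ is strictly psh near $\LL$ for small $\alpha>0$. Then $\rho=\max(-e^{-\alpha v},-c)$ has the properties required in (2).

\subsection{Optimality}
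Let $p\in\LL$ be a singular point with $\kappa_p=\kappa(\LL)=:\kappa$, and let $\rho$ be a negative continuous psh function on $S\setminus\LL$. Choose $(x_0,y_0)\notin\LL$ close to $p$. For $\xi\in\overline{\Sigma_p}$, put
\[ P(\xi)=(x_0e^{\lambda_1\xi},y_0e^{\lambda_2\xi}),\qquad H(\xi)=-\rho(P(\xi)). \]
The function $H$ is positive and superharmonic, and $|\log d_\LL(P(\xi))|\asymp1+|\xi|$ by \eqref{eq:dist}. We apply the minimum principle on $\Sigma_p\cap\{|\xi|>1\}$.

The harmonic function $\Re\,\xi^{-\kappa}$ vanishes on the two sides and at infinity. Hence $H(r)\ge cr^{-\kappa}$ for real $r\ge1$. This excludes $-\rho\asymp|\log d_\LL|^{-\varepsilon}$ for $\varepsilon>\kappa$, and $-\rho\asymp d_\LL^{\,\alpha}$ for $\alpha>0$.

Finally, suppose $-\rho\asymp|\log d_\LL|^{-\kappa}$, so that $H\asymp r^{-\kappa}$ for $r=|\xi|\geq1$. The harmonic function
\[ \Re(\xi^{-\kappa}\log\xi)=r^{-\kappa}(\cos\kappa\vartheta\,\log r+\vartheta\sin\kappa\vartheta) \]
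is $O(r^{-\kappa})$ on the boundary and tends to $0$ at infinity. Hence $H(r)\ge cr^{-\kappa}\log r$ for real $r\geq 1$, a contradiction. This completes the proof of Theorem \ref{t:main}. \qed

\section{The Julia set of a rational mapping is thin}\label{s:julia}

We prove Theorem \ref{t:julia} by the method of Section \ref{s:thin}. No penalty is needed here, but critical points must be allowed.

For $q\in J$, let $t_q$ be a stereographic coordinate centered at $q$, and let $\Lambda_q$ and $\Omega_q$ be the Julia and Fatou sets in this coordinate. Since $J$ is not the sphere, it is nowhere dense, and (P4) holds by compactness. Choose $r_0\le1/4$ such that $t_{f(q)}\circ f\circ t_q^{-1}$ maps $D(r_0)$ into $\D$ for all $q\in J$.

Fix $q\in J$. Let $f_k^\sharp$ be the norm of the derivative of $f^k\circ t_q^{-1}$, from the Euclidean metric to the spherical metric $|dt|/(1+|t|^2)$. Given $w\in\Lambda_q\cap D(r_0)$, put $q_k=f^k(t_q^{-1}(w))$ and $h_k=t_{q_k}\circ f^k\circ t_q^{-1}$. Then $h_k(w)=0$ and $f_k^\sharp=|h_k'|/(1+|h_k|^2)$.

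\begin{lemma}\label{l:fill}
Let $\Delta\subset D(r_0)$ be a closed disc of radius at most $2s$ containing $w$. Assume that $f_k^\sharp\le B$ on $\partial\Delta$ for $0\leq k\le n$, where $8sB<r_0$. Then $h_k$ is holomorphic and $|h_k'|\le2B$ on $\Delta$ for $0\leq k\le n$.
\end{lemma}

\begin{proof}
We have $|h_0|\le1$ on $\Delta$. If $|h_k|\le1$ on $\Delta$, then $|h_k'|\le2B$ on $\partial\Delta$, hence on $\Delta$. So $|h_k|\le8sB<r_0$, and $|h_{k+1}|\le1$ on $\Delta$.
\end{proof}

Let $r\le r_0$, and let $R$ be the weight of Section \ref{s:thin} for a covering of $\Omega_q\cap D(r)$. Lemma \ref{l:weight} holds unchanged. For $n_0\ge0$, let $Q$ be the supremum of $f_k^\sharp(w)R(w)$ over $k\le n_0$ and $w\in D(r)$, which is finite. We claim that $Q$ is bounded by a constant $Q_0$ depending only on $f$, $\alpha$ and $\beta$.

We may assume $Q>2C_1$. Choose $w$ and $n\leq n_0$ such that $M=f_n^\sharp(w)$ satisfies $MR(w)>Q/2$; in particular $w\in\Lambda_q$. Put $\eta=r_0/(17C_1)$ and $s=\eta/M$, so that $s/R(w)\le2/Q$. On the circle of Lemma \ref{l:weight}(2) we have $f_k^\sharp\le2C_1M$ for $k\le n$. By Lemma \ref{l:fill}, the function $H(\zeta)=h_n(w+s\zeta)$ satisfies $|H'|\le4C_1\eta$ on $\D$, and $|H'(0)|=\eta$. It is therefore univalent on a disc centered at $0$ whose radius depends only on $C_1$. By (P4), Koebe's theorems and the complete invariance of the Fatou set, $\Omega_q\cap D(w,s)$ contains a disc of radius $cs$, with $c>0$ constant. Lemma \ref{l:weight}(1) gives $c^\alpha\le(2/Q)^\nu$, which proves the claim.

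Let $c_0=2^{-1-1/\nu}$ and fix $\delta'\le1/4$ with $8\delta'Q_0/c_0<r_0$. Suppose that $\HH^\alpha(\Omega_q\cap D(r))<\delta r^\alpha$, with $\delta$ small in terms of $\delta'$. As in Proposition \ref{p:montel}, there are a covering and a circle, of center $0$ and radius in $[\delta'r,2\delta'r]$, on which $R\ge c_0r$. On this circle $f_k^\sharp\le Q_0/(c_0r)$ for all $k$. By Lemma \ref{l:fill} with $w=0$, the $f_k^\sharp$ are uniformly bounded on $D(\delta'r)$. The iterates of $f$ are then normal near $q$, contrary to $q\in J$.

Thus $\HH^\alpha(\Omega_q\cap D(r))\ge\delta r^\alpha$ for all $q\in J$ and $r\le r_0$, and $J$ is thin by Lemma \ref{l:brownian}. \qed

\end{document}
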